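\documentclass[reqno,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\title{When are Boolean functions tamer or more stable than Majority?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Boolean functions, tameness, noise stability, product spaces}

\begin{document}

\begin{abstract}
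The Majority is Stablest theorem and Bourgain's Fourier tail theorem break down when the bias of the bits tends to zero. We prove versions of both which hold uniformly over all product spaces. A function that is more stable than Majority must be sensitive to configurations of bounded size. A Boolean function with weight \(o(k^{-1/2})\) above level \(k\) is close to one of bounded total influence. From the first result we deduce the sharp form of the non-tameness theorems of Forsstr\"om and of Long, namely that Majority is also tamest. For instance, a balanced transitive function of fair bits changes its value unboundedly often in unit time with probability at least \(\frac{2}{\pi}\arccos(1/e)-o(1)\), and this constant is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to determine when a sequence of Boolean functions can withstand noise better than Majority does, with no restriction on the bias of the bits. We consider both the number of times that the output changes while the input is being resampled, as in~\cite{js,f1,f2,long}, and the correlations between the outputs at fixed times.

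We begin with the setting. A \emph{product space} is a product \(\Omega=\Omega_1\times\dots\times\Omega_n\) of finite probability spaces with full support. The main example is the \emph{\(p\)-biased cube}, where each factor is \(\{0,1\}\) and gives mass \(p\) to \(1\). Let \((X_t)_{t\geq0}\) be the stationary process on \(\Omega\) whose coordinates are resampled independently at rate one. For \(S\subseteq[n]\coloneqq\{1,\dots,n\}\), we write \(x(S)\) for the restriction of \(x\) to \(S\), and \(R_ix\) denotes \(x\) with its \(i\)th coordinate resampled. For \(g\colon\Omega\to\R\), we write \(\E g\coloneqq\E[g(X_0)]\) and \(\|g\|^2\coloneqq\E g^2\), and define the \emph{total influence} of \(g\) by
\[
I(g)\coloneqq\sum_{i\in[n]}\E\bigl|g(R_iX_0)-g(X_0)\bigr|.
\]
We study sequences \((f_n)\) indexed by an infinite set of integers, where \(f_n\) is defined on a product space with \(n\) factors. These factors may depend on \(n\) in any way.

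For a Boolean, that is \(\{0,1\}\)-valued, function \(f\), let \(C_f\) be the number of times in \((0,1)\) at which \(f(X_t)\) changes. Following Jonasson and Steif~\cite{js}, a sequence \((f_n)\) is \emph{tame} if \((C_{f_n})\) is tight, and \emph{non-degenerate} if \(\E f_n\) stays away from \(0\) and \(1\). A function on the cube is \emph{transitive} if it is invariant under a transitive group of permutations of the bits, and \emph{increasing} if it is non-decreasing in each bit.

Jonasson and Steif conjectured that a non-degenerate transitive sequence with \(\E C_{f_n}\to\infty\) is never tame. Forsstr\"om~\cite{f1} gave counter-examples with polynomially small bias \(p_n\). In~\cite{f2} she proved non-tameness for non-degenerate increasing functions with equal influences, when \(p_n\) is bounded away from \(0\) and \(1\). Recently, Long~\cite{long} proved the conjecture whenever
\begin{equation}\label{eq: bias}
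n\min(p_n,1-p_n)^r\to\infty\qquad\text{for every }r>0 .
\end{equation}
These theorems do not determine how likely it is that \(C_{f_n}\) is large, and they do not apply when \(p_n\) is polynomially small. In that range the obstruction is the presence of small configurations with a large effect on the function. To measure this, let
\[
B_d(g)(x)\coloneqq\max_{|S|\leq d}\,\bigl|\E\bigl[g(X_0)\mid X_0(S)=x(S)\bigr]\bigr|.
\]

\begin{definition}
A sequence of functions \(f_n\) with values in \([0,1]\) is \emph{resilient} if \(\E B_d(f_n-\E f_n)\to0\) for every \(d\geq1\).
\end{definition}

Let \((U_t)\) be the stationary Ornstein--Uhlenbeck process with covariance \(e^{-|t-s|}\), let \(\Phi\) be the standard normal distribution function, and put
\[
q(\mu)\coloneqq P\bigl(\Phi(U_t)\leq\mu\text{ for all }t\in[0,1]\bigr)+P\bigl(\Phi(U_t)\geq\mu\text{ for all }t\in[0,1]\bigr).
\]

\begin{theorem}[Majority is tamest]\label{theorem: tamest}
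Let \(f_n\) be Boolean functions on the \(p_n\)-biased cube with \(\E f_n\to\mu\in(0,1)\). Assume that either
\begin{enumerate}[(a)]
\item each \(f_n\) is transitive and~\eqref{eq: bias} holds, or
\item each \(f_n\) is increasing and \((f_n)\) is resilient, with \((p_n)\) arbitrary.
\end{enumerate}
Then, for every \(K\geq0\),
\[
\limsup_{n\to\infty}P(C_{f_n}\leq K)\leq q(\mu).
\]
\end{theorem}

\begin{remark}
The bound is attained whenever \(np_n(1-p_n)\to\infty\). Indeed, the normalised sum of the bits then converges to \(U\) as a process, so the threshold functions \(\one(\sum_ix(i)\geq\theta_n)\) with mean tending to \(\mu\) satisfy \(P(C_{f_n}=0)\to q(\mu)\). By the arcsine law, \(q(1/2)=\frac2\pi\arcsin(1/e)<0.24\).

Since \(q(\mu)<1\), case (a) contains the main theorem of~\cite{long}. Case (b) contains that of~\cite{f2}, because the functions considered there have influences \(O(n^{-1/2})\) and are therefore resilient. Case (b) also covers polynomially small biases, and applies for example to random \(k\)-SAT (see Remark~\ref{remark: sat}).
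\end{remark}

Theorem~\ref{theorem: tamest} rests on our main result, which concerns arbitrary functions on arbitrary product spaces. To state it, we separate the part of a function that is explained by small configurations from the rest.

\begin{definition}
Let \((f_n)\) and \((g_n)\) be sequences of functions with values in \([0,1]\). We call \((g_n)\) \emph{local} if for every \(\varepsilon>0\) there are functions \(g_n'\) with \(\sup_nI(g'_n)<\infty\) and \(\limsup_n\|g_n-g_n'\|<\varepsilon\). We call \((g_n)\) a \emph{local part} of \((f_n)\) if it is local and \(\E B_d(f_n-g_n)\to0\) for every \(d\geq1\).
\end{definition}

Thus \((f_n)\) is resilient exactly when the constants \(\E f_n\) form a local part. Given times \(\mathbf t=(t_1,\dots,t_r)\) with \(0\leq t_1<\dots<t_r\), define
\[
\Lambda_{\mathbf t}(a_1,\dots,a_r)\coloneqq P\bigl(\Phi(U_{t_j})\leq a_j\text{ for all }j\in[r]\bigr),\qquad a_1,\dots,a_r\in[0,1].
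\]

\begin{theorem}\label{theorem: main}
Let \((f_n)\) be a sequence of functions with values in \([0,1]\), on arbitrary product spaces.
\begin{enumerate}[(i)]
\item Some subsequence of \((f_n)\) has a local part.
\item If \((g_n)\) is a local part of \((f_n)\), then for every \(\mathbf t\),
\[
\limsup_{n\to\infty}\Bigl(\E\prod_{j\in[r]}f_n(X_{t_j})-\E\,\Lambda_{\mathbf t}\bigl(g_n(X_{t_1}),\dots,g_n(X_{t_r})\bigr)\Bigr)\leq0 .
\]
\end{enumerate}
\end{theorem}

This is sharp for every local sequence \((g_n)\). If \(\Sigma_n\) is the normalised sum of \(n\) additional fair bits, then \(\one(\Phi(\Sigma_n)\leq g_n)\) has local part \((g_n)\) and gives equality, by the central limit theorem. The case of two times and a constant local part reads as follows.

\begin{corollary}[Majority is stablest in every product space]\label{corollary: mis}
For all \(t,\varepsilon>0\) there are \(d\geq1\) and \(\tau>0\) with the following property. If \(\Omega\) is any product space, \(f\colon\Omega\to[0,1]\) has mean \(\mu\), and
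\[
\E\bigl[f(X_0)f(X_t)\bigr]>\Lambda_{(0,t)}(\mu,\mu)+\varepsilon,
\]
then with probability at least \(\tau\) there is a set \(S\) with \(|S|\leq d\) and \(\bigl|\E[f(X_0)\mid X_0(S)]-\mu\bigr|\geq\tau\).
\end{corollary}

\begin{remark}
The point is that \(d\) and \(\tau\) do not depend on \(\Omega\). The original theorem of Mossel, O'Donnell and Oleszkiewicz~\cite{moo} assumes small influences, and Mossel~\cite{m2} relaxed this to resilience. In both, the parameters deteriorate with the smallest atom of the factors. For small influences this is unavoidable: the OR of \(n\) bits with bias \((\log2)/n\) has influences \(O(1/n)\), and is more stable than Majority for small \(t\).

Keevash, Lifshitz, Long and Minzer~\cite{kllm} proved an invariance principle for small \(p\) under the stronger hypothesis that all generalised influences are small. The conclusion of Corollary~\ref{corollary: mis} is that of Bourgain's sharp threshold theorem~\cite{b99}, which assumes bounded total influence.
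\end{remark}

Our last result is a structure theorem. Let \(W_{>k}(f)\) be the squared norm of the part of \(f\) of degree larger than \(k\) (see Section~\ref{sec: background}). For Boolean \(f\) we have \(W_{>k}(f)\leq P(f(X_0)\neq f(X_{1/k}))\).

\begin{theorem}[Bourgain's tail theorem in every product space]\label{theorem: tail}
There is an absolute constant \(C\) with the following property. For every product space, every Boolean function \(f\) on it, every integer \(k\geq1\) and every \(\varepsilon\in(0,1)\), there is a Boolean function \(g\) with
\[
P\bigl(f(X_0)\neq g(X_0)\bigr)\leq C\bigl(\sqrt k\,W_{>k}(f)+\varepsilon\bigr)\qquad\text{and}\qquad I(g)\leq(2k/\varepsilon)^{Ck^2}.
\]
\end{theorem}

\begin{remark}
For fair bits this is due to Bourgain~\cite{b02}, and in sharp form to Kindler, Kirshner and O'Donnell~\cite{kko}. Majority shows that the factor \(\sqrt k\) is optimal. For all biases, Dinur, Filmus and Harsha~\cite{dfh} proved a structure theorem in which the error is \(W_{>k}(f)\) times an unspecified function of \(k\).

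Hatami~\cite{h} showed that on any product space a Boolean function of bounded total influence is close to a pseudo-junta of bounded size. His hypothesis gives \(W_{>k}(f)=O(1/k)\) for all \(k\). Combining his theorem with Theorem~\ref{theorem: tail}, we see that it suffices for \(\sqrt k\,W_{>k}(f)\) to be small for a single \(k\). We have not tried to optimise the bound on \(I(g)\).
\end{remark}

The proofs replace each factor \(\Omega_i\) by a random sample of \(m\) of its points, and apply Gaussian theorems on the resulting copy of \([m]^n\). Sampling in two rounds, with a uniform second round, is not new. It is related to symmetrisation~\cite{b80}, and it is used in~\cite{dfh}, where an agreement theorem then glues the approximations found in the different samples. We use instead that for \(m\) much larger than \(d\), sampling nearly preserves each individual component of degree at most \(d\). Thus nothing has to be glued, and the sharp constants survive.

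Section~\ref{sec: background} fixes notation and collects the known results that we use. Section~\ref{sec: sampling} is devoted to the sampling. Theorems~\ref{theorem: main} and~\ref{theorem: tail} are proved in Section~\ref{sec: stability}, and Theorem~\ref{theorem: tamest} in Section~\ref{sec: tameness}.

\section{Background and notations}\label{sec: background}

We first recall the Efron--Stein decomposition, for which~\cite[Chapter 8]{od} is a reference. Let \(E_i\) be the operator which averages over the \(i\)th coordinate, and let \(L_i\coloneqq\mathrm{Id}-E_i\). The functions
\[
g_S\coloneqq\prod_{i\in S}L_i\prod_{i\notin S}E_i\,g,\qquad S\subseteq[n],
\]
are orthogonal and sum to \(g\), and \(g_S\) depends only on \(x(S)\). We put \(g^{\leq d}\coloneqq\sum_{|S|\leq d}g_S\) and \(W_{>d}(g)\coloneqq\|g-g^{\leq d}\|^2\), and say that \(g\) has degree at most \(d\) if \(g=g^{\leq d}\). Since \(\E[g(X_0)\mid X_0(S)]=\sum_{T\subseteq S}g_T(X_0)\), inclusion--exclusion gives
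\begin{equation}\label{eq: boost}
2^{-d}B_d(g)\leq\max_{|T|\leq d}|g_T|\leq2^dB_d(g).
\end{equation}
The process \(X\) is reversible, with generator \(-L\), where \(L\coloneqq\sum_iL_i\), and with semigroup \(P_tg=\sum_Se^{-t|S|}g_S\). Writing \(\Delta_ig\coloneqq g(R_iX_0)-g(X_0)\), its Dirichlet form is
\[
\cE(g)\coloneqq\sum_S|S|\,\|g_S\|^2=\sum_i\|L_ig\|^2=\frac12\sum_i\E(\Delta_ig)^2 .
\]
We will use the square function inequality of Bourgain~\cite{b80} (see also~\cite[Section 10.4]{od}): for each \(d\) there is \(C_d\) such that, on every product space, every \(g\) of degree at most \(d\) satisfies
\begin{equation}\label{eq: square function}
\E g^4\leq C_d\,\E\Bigl(\sum_Sg_S^2\Bigr)^2 .
\end{equation}

The next lemma produces functions of bounded total influence. The idea of keeping only the large values of the components comes from~\cite{b99,h}.

\begin{lemma}\label{lemma: truncation}
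Let \(\|g\|\leq1\), \(d\geq1\) and \(\tau>0\), and define \(b\coloneqq\sum_{|T|\leq d}\bigl(g_T\one(|g_T|>\tau)\bigr)_T\). Then \(I(b)\leq d2^{d+1}/\tau\), and
\[
\langle g,b\rangle=\sum_{|T|\leq d}\E\bigl[g_T^2;|g_T|>\tau\bigr],\qquad\|g^{\leq d}-b\|^2\leq\sum_{|T|\leq d}\E\bigl[g_T^2;|g_T|\leq\tau\bigr].
\]
\end{lemma}

\begin{proof}
The displayed relations hold because the maps \(u\mapsto u_T\) are orthogonal projections with orthogonal ranges. For \(u=g_T\one(|g_T|>\tau)\) we have \(I(u_T)\leq2|T|\,\|u_T\|_1\leq2d\,2^d\|u\|_1\leq d2^{d+1}\|g_T\|^2/\tau\). Summing over \(T\) gives the bound on \(I(b)\).
\end{proof}

We need two theorems about Gaussian space. In both, \((\gamma_t)\) is a process in \(\R^N\) whose coordinates are independent copies of \(U\).

\begin{theorem}[Borell~\cite{bor}, Neeman~\cite{nee}]\label{theorem: borell}
If \(\phi_1,\dots,\phi_r\colon\R^N\to[0,1]\) are measurable, then
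\[
\E\prod_{j\in[r]}\phi_j(\gamma_{t_j})\leq\Lambda_{\mathbf t}\bigl(\E\phi_1(\gamma_0),\dots,\E\phi_r(\gamma_0)\bigr).
\]
\end{theorem}

For indicator functions, this says that parallel half-spaces are optimal. The general case follows by applying it to the sets \(\{(y,u)\in\R^{N+1}\colon\Phi(u)\leq\phi_j(y)\}\), since \(\Lambda_{\mathbf t}(a_1,\dots,a_r)\geq\prod_ja_j\) by Slepian's inequality. Note also that \(\Lambda_{\mathbf t}\) is \(1\)-Lipschitz in each variable.

\begin{theorem}[Kindler, Kirshner and O'Donnell~\cite{kko}]\label{theorem: kko}
There is an absolute constant \(C_0\) such that, for every measurable \(\phi\colon\R^N\to\{0,1\}\), every \(k\geq1\) and every polynomial \(\phi'\) of degree at most \(k\),
\[
\Var\phi(\gamma_0)\leq C_0\sqrt k\;\E\bigl(\phi(\gamma_0)-\phi'(\gamma_0)\bigr)^2 .
\]
\end{theorem}

Finally, we recall the invariance principle. Give \([m]^n\) the uniform measure, and let \((Z_t)\) be the resampling process on it. Fix an orthonormal basis \(\xi_1,\dots,\xi_{m-1}\) of the mean zero functions on \([m]\). A function \(Q\colon[m]^n\to\R\) of degree at most \(d\) is, in a unique way, a polynomial of degree at most \(d\) in the variables \(\xi_a(z(i))\) in which no monomial contains two variables with the same \(i\). For \(J\subseteq[n]\), let \(Q^J(z,y)\) be obtained by replacing \(\xi_a(z(i))\) with a real variable \(y_{i,a}\) whenever \(i\notin J\). We take \(\gamma\) to be indexed by these pairs \((i,a)\) and independent of \(Z\), and write \(Q^J_t\coloneqq Q^J(Z_t,\gamma_t)\).

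By orthonormality, \(Q^J_0\) and \(Q(Z_0)\) have the same first two moments, and
\begin{equation}\label{eq: hybrid}
\E\bigl[Q^J(z,\gamma_0)\bigr]=\sum_{T\subseteq J}Q_T(z),\qquad\E\Var\bigl(Q_0^J\mid Z_0\bigr)=\sum_{T\not\subseteq J}\|Q_T\|^2 .
\end{equation}
Hypercontractivity (see~\cite[Section 3]{moo} and~\cite[Chapter 10]{od}) gives, for every \(J\), including \(J=[n]\),
\begin{equation}\label{eq: hyper}
\|Q^J_0\|_4\leq(3m)^{d/2}\|Q\| .
\end{equation}
The following lemma is a form of the invariance principle of~\cite{moo,m1}. Here and below, ``the \(M\) largest'' means all of them if \(n\leq M\).

\begin{lemma}\label{lemma: invariance}
Let \(Q\) have degree at most \(d\) and \(\|Q\|\leq1\), and let \(J\) contain the indices of the \(M\) largest of the numbers \(\|L_iQ\|\). If \(\Psi\colon\R^r\to\R\) is \(1\)-Lipschitz in each variable, then
\[
\bigl|\E\Psi\bigl(Q(Z_{t_1}),\dots,Q(Z_{t_r})\bigr)-\E\Psi\bigl(Q^J_{t_1},\dots,Q^J_{t_r}\bigr)\bigr|\leq c_r(3m)^{d/2}d^{1/2}M^{-1/6},
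\]
where \(c_r\) depends only on \(r\).
\end{lemma}

\begin{proof}
Mollifying \(\Psi\) at scale \(\lambda\) changes it by \(O(\lambda)\) and makes its third derivatives \(O(\lambda^{-2})\). For one \(i\notin J\) at a time, replace the array \((\xi_a(Z_{t_j}(i)))_{a,j}\) by \((\gamma_{t_j}(i,a))_{a,j}\). The two arrays are centred and have the same covariances. By Taylor's formula and~\eqref{eq: hyper} applied to \(L_iQ\), the replacement costs \(O(\lambda^{-2}(3m)^{3d/2}\|L_iQ\|^3)\). Since \(\sum_i\|L_iQ\|^2\leq d\), we have \(\sum_{i\notin J}\|L_iQ\|^3\leq d^{3/2}M^{-1/2}\). It remains to choose \(\lambda=(3m)^{d/2}d^{1/2}M^{-1/6}\).
\end{proof}

\section{A comparison with \texorpdfstring{\([m]^n\)}{[m]n} using random samples}\label{sec: sampling}

Fix a product space \(\Omega\) and an integer \(m\geq2\). Let \(Y=(Y_i^a)_{i\in[n],a\in[m]}\) be an array of independent random variables, where \(Y^a_i\) has the law of \(X_0(i)\). For \(z\in[m]^n\), the point \(Y^z\coloneqq(Y_i^{z(i)})_{i\in[n]}\) has the law of \(X_0\). To each \(g\colon\Omega\to\R\) we associate the random function
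\[
g^*\colon[m]^n\to\R,\qquad g^*(z)\coloneqq g(Y^z).
\]
Norms, components and influences of \(g^*\) are computed on \([m]^n\) with \(Y\) fixed, and \(\E_Y\) denotes expectation over \(Y\). This section establishes the following proposition, in which nothing depends on \(\Omega\).

\begin{proposition}\label{proposition: sampling}
Let \(g\colon\Omega\to\R\).
\begin{enumerate}[(i)]
\item We have \(\E_Y\|g^*\|^2=\|g\|^2\) and \(\E_YI(g^*)\leq I(g)\), and \(\E_YW_{>k}(g^*)\leq W_{>k}(g)\) for all \(k\).
\item For every \(d\geq1\),
\[
\E_Y\sum_{|T|\leq d}\bigl\|(g^*)_T-(g_T)^*\bigr\|^2\leq\frac{2d}{m}\|g\|^2 .
\]
\item For every continuous \(\Psi\colon[0,1]^r\to\R\) there are numbers \(\omega_\Psi(m)\), which depend only on \(\Psi\) and \(m\) and tend to \(0\) as \(m\to\infty\), such that if \(g\) takes values in \([0,1]\), then
\[
\bigl|\E\Psi\bigl(g(X_{t_1}),\dots,g(X_{t_r})\bigr)-\E_Y\E\Psi\bigl(g^*(Z_{t_1}),\dots,g^*(Z_{t_r})\bigr)\bigr|\leq\omega_\Psi(m).
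\]
\end{enumerate}
\end{proposition}

The proposition will follow from an identity which says that sampling thins out the spectrum. For \(S\subseteq[n]\), let \(\mathcal T_S\) be the random set obtained by deleting each element of \(S\) independently with probability \(1/m\).

\begin{lemma}\label{lemma: thinning}
For any real numbers \(\lambda(S,T)\), indexed by \(T\subseteq S\subseteq[n]\),
\[
\E_Y\Bigl\|\sum_S\sum_{T\subseteq S}\lambda(S,T)\bigl((g_S)^*\bigr)_T\Bigr\|^2=\sum_S\|g_S\|^2\,\E\bigl[\lambda(S,\mathcal T_S)^2\bigr].
\]
\end{lemma}

\begin{proof}
For \(z,z'\in[m]^n\), we have
\[
\E_Y\bigl[g_S(Y^z)g_{S'}(Y^{z'})\bigr]=\|g_S\|^2\,\one\bigl(S=S'\text{ and }z(S)=z'(S)\bigr).
\]
Indeed, unless the indicator equals one, some entry of \(Y\) occurs in only one of the two factors, and integrating over this entry gives zero. Consequently, terms with different \(S\) are orthogonal in expectation. Moreover, \((g_S)^*\), viewed as a vector indexed by \([m]^S\), has second moment matrix \(\|g_S\|^2\,\mathrm{Id}\). The projection onto the component \(T\) has rank \((m-1)^{|T|}\), and hence
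\[
\E_Y\bigl\|\bigl((g_S)^*\bigr)_T\bigr\|^2=\|g_S\|^2(m-1)^{|T|}m^{-|S|}=\|g_S\|^2P(\mathcal T_S=T).
\]
Terms with different \(T\) are orthogonal for every \(Y\), and the identity follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition: sampling}]
(i) Each \(Y^z\) has the law of \(X_0\). If \(z\) and \(z'\) differ exactly at \(i\), then \((Y^z,Y^{z'})\) has the law of \((X_0,R_iX_0)\). This gives the first two claims. The third holds because \((g^{\leq k})^*\) has degree at most \(k\).

(ii) For each \(T\),
\[
(g^*)_T-(g_T)^*=\sum_{S\supsetneq T}\bigl((g_S)^*\bigr)_T-\sum_{T'\subsetneq T}\bigl((g_T)^*\bigr)_{T'} .
\]
By Lemma~\ref{lemma: thinning}, the expected squared norm of this function is
\[
\sum_{S\supsetneq T}\|g_S\|^2P(\mathcal T_S=T)+\|g_T\|^2P(\mathcal T_T\neq T).
\]
Now sum over \(|T|\leq d\). If \(|S|\leq d\), the coefficient of \(\|g_S\|^2\) is \(2P(\mathcal T_S\neq S)\leq2d/m\). If \(|S|>d\), the coefficient is \(P(|\mathcal T_S|\leq d)\). This is at most \((d+1)/m\), since one of any \(d+1\) given elements of \(S\) must be deleted.

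(iii) Let \(u\colon\Omega\to[0,1]\) and \(t>0\), and apply Lemma~\ref{lemma: thinning} to \(u\) with \(\lambda(S,T)=e^{-t|T|}-e^{-t|S|}\in[0,1]\). By convexity,
\[
\E\bigl[\lambda(S,\mathcal T_S)^2\bigr]\leq\E\bigl[\lambda(S,\mathcal T_S)\bigr]=\Bigl(\frac1m+\Bigl(1-\frac1m\Bigr)e^{-t}\Bigr)^{|S|}-e^{-t|S|}\leq\frac1m ,
\]
and so
\begin{equation}\label{eq: intertwining}
\E_Y\bigl\|P_t(u^*)-(P_tu)^*\bigr\|^2\leq1/m .
\end{equation}
Suppose that \(\Psi(a)=\prod_ja_j^{k_j}\) is a monomial. Define
\[
u_r\coloneqq g^{k_r},\quad u_j\coloneqq g^{k_j}P_{t_{j+1}-t_j}u_{j+1},\qquad v_r\coloneqq(g^*)^{k_r},\quad v_j\coloneqq(g^*)^{k_j}P_{t_{j+1}-t_j}v_{j+1}.
\]
By the Markov property, the two expectations in (iii) are \(\E u_1=\E_Y\E u_1^*\) and \(\E_Y\E v_1\). By~\eqref{eq: intertwining} and downward induction on \(j\), we have \((\E_Y\|v_j-u_j^*\|^2)^{1/2}\leq(r-j)/\sqrt m\). This proves (iii) for monomials. The general case follows by approximating \(\Psi\) uniformly with polynomials.
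\end{proof}

\section{Proofs of the results on noise stability}\label{sec: stability}

We treat the two parts of Theorem~\ref{theorem: main} separately, and then turn to Corollary~\ref{corollary: mis} and Theorem~\ref{theorem: tail}. Throughout, \(\psi(y)\) denotes the point of \([0,1]\) closest to \(y\). Note that \(I(\psi\circ g)\leq I(g)\).

\begin{proof}[Proof of Theorem~\ref{theorem: main}(i)]
For integers \(K\geq1\), let \(g_{n,K}\) be the nearest point to \(f_n\) in the closed convex set \(\{g\colon I(g)\leq K\}\), and let \(D_n(K)\coloneqq\|f_n-g_{n,K}\|^2\). Since \(\psi\circ g_{n,K}\) lies in the same set and is no further from \(f_n\), the function \(g_{n,K}\) takes values in \([0,1]\).

Pass to a subsequence along which \(D_n(K)\to D(K)\) for every \(K\), and let \(D\) be the decreasing limit of \(D(K)\). Choose \(K_n\to\infty\) so slowly that \(D_n(K_n)\to D\), and put \(g_n\coloneqq g_{n,K_n}\). As \(g_n\) is a projection onto a convex set,
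\begin{equation}\label{eq: projection}
\langle f_n-g_n,w-g_n\rangle\leq0\qquad\text{whenever }I(w)\leq K_n .
\end{equation}
Taking \(w=g_{n,K}\) gives \(\limsup_n\|g_n-g_{n,K}\|^2\leq D(K)-D\). Hence \((g_n)\) is local.

Now fix \(d\) and \(\tau\), let \(u_n\coloneqq f_n-g_n\), and let \(b_n\) be the function associated with \(u_n\) in Lemma~\ref{lemma: truncation}. For fixed \(K\) and large \(n\), we may take \(w=g_{n,K}+b_n\) in~\eqref{eq: projection}. This yields
\[
\tau^2P\Bigl(\max_{|T|\leq d}|(u_n)_T(X_0)|>\tau\Bigr)\leq\langle u_n,b_n\rangle\leq\|g_n-g_{n,K}\| .
\]
Letting \(n\to\infty\) and then \(K\to\infty\), we see that the left-hand side tends to zero. Since \(\tau\) is arbitrary and \(B_d(u_n)\leq1\), it follows from~\eqref{eq: boost} that \(\E B_d(u_n)\to0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: main}(ii)]
We may assume that \(r\geq2\). Let \(\delta\coloneqq\min_j(t_{j+1}-t_j)\), and fix \(\varepsilon\in(0,1/e)\). Constants in \(O(\cdot)\) depend only on \(r\), and we drop the index \(n\). We choose the following parameters in order, none of them depending on \(n\).
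\begin{itemize}
\item A number \(K\geq1\) such that, for all large \(n\), there is \(g'\colon\Omega\to[0,1]\) with \(I(g')\leq K\) and \(\|g-g'\|\leq\varepsilon\).
\item The time \(s\coloneqq\varepsilon^2\min(\delta,1/K)\), and an integer \(d\) with \(e^{-sd}\leq\varepsilon\). In particular, \(sd\geq1\).
\item An integer \(m\geq2d/\varepsilon^2\) such that \(\omega_\Psi(m)\leq\varepsilon\), both for \(\Psi=\Lambda_{\mathbf t}\) and for \(\Psi(a)=\prod_ja_j\).
\item An integer \(M\) so large that the bound in Lemma~\ref{lemma: invariance} is at most \(\varepsilon\), and also \((3m)^d(K/\varepsilon^2)^{3/2}M^{-1/2}\leq\varepsilon^2\).
\end{itemize}
Let \(F\coloneqq f^*\), \(G\coloneqq g^*\), \(G'\coloneqq(g')^*\) and \(Q\coloneqq(P_sF)^{\leq d}\). Let \(J\) consist of the indices of the \(M\) largest of the numbers \(\|L_iQ\|\), together with the indices of the \(M\) largest of the numbers \(\|L_iG'\|_1\). Then \(J\) depends on \(Y\), and \(|J|\leq2M\). Define the contraction \(A\) on functions on \([m]^n\) by
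\[
AH\coloneqq\sum_{T\subseteq J,\ |T|\leq d}e^{-s|T|}H_T .
\]
We will show that, for every \(Y\),
\begin{equation}\label{eq: step one}
\E\prod_jF(Z_{t_j})\leq\E\,\Lambda_{\mathbf t}\bigl(G(Z_{t_1}),\dots,G(Z_{t_r})\bigr)+r\|AF-G\|+O(\varepsilon),
\end{equation}
and that
\begin{equation}\label{eq: step two}
\limsup_{n\to\infty}\E_Y\|AF-G\|=O(\varepsilon).
\end{equation}
Averaging~\eqref{eq: step one} over \(Y\), applying Proposition~\ref{proposition: sampling}(iii) to both sides and letting \(\varepsilon\to0\) then proves the theorem.

\smallskip\noindent\emph{Proof of~\eqref{eq: step one}.}
We first replace \(F\) by \(P_sF\) in the product, one factor at a time. By the Markov property and reversibility, each replacement changes the expectation by \(\langle H_1H_2,F-P_sF\rangle\). Here \(H_1\) and \(H_2\) are the conditional expectations of the earlier and of the later factors, so each is \(P_\delta\) applied to a function with values in \([0,1]\). Hence
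\[
\cE(H_1H_2)\leq2\cE(H_1)+2\cE(H_2)\leq4\max_kke^{-2\delta k}\leq1/\delta .
\]
Since \((1-e^{-y})^2\leq y\), the change is at most \(\|(\mathrm{Id}-P_s)(H_1H_2)\|\leq\sqrt{s/\delta}\leq\varepsilon\).

Next, \(P_sF\) takes values in \([0,1]\) and \(\|P_sF-Q\|\leq e^{-sd}\leq\varepsilon\). We may therefore replace each factor by \(\psi(Q(Z_{t_j}))\), and then, by Lemma~\ref{lemma: invariance}, by \(\psi(Q^J_{t_j})\), at a total cost of \(O(\varepsilon)\). Conditioning on \(Z\) and applying Theorem~\ref{theorem: borell}, we obtain
\[
\E\prod_jF(Z_{t_j})\leq\E\,\Lambda_{\mathbf t}\bigl(\beta(Z_{t_1}),\dots,\beta(Z_{t_r})\bigr)+O(\varepsilon),\qquad\text{where }\beta(z)\coloneqq\E\,\psi\bigl(Q^J(z,\gamma_0)\bigr).
\]
By~\eqref{eq: hybrid}, \(\E\,Q^J(z,\gamma_0)=AF(z)\). Using Lemma~\ref{lemma: invariance} once more,
\[
\|\beta-AF\|_1\leq\E\dist\bigl(Q_0^J,[0,1]\bigr)\leq\E\dist\bigl(Q(Z_0),[0,1]\bigr)+\varepsilon\leq2\varepsilon .
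\]
As \(\Lambda_{\mathbf t}\) is \(1\)-Lipschitz in each variable,~\eqref{eq: step one} follows.

\smallskip\noindent\emph{Proof of~\eqref{eq: step two}.}
We have
\[
\|AF-G\|\leq\|A(F-G)\|+2\|G-G'\|+\|AG'-G'\| ,
\]
and \(\E_Y\|G-G'\|^2\leq\varepsilon^2\). To bound the first term, let \(u\coloneqq f-g\). The set \(J\) has at most \((2M+1)^d\) subsets of size at most \(d\). Hence, by~\eqref{eq: boost},
\[
\|A(F-G)\|^2\leq2\sum_{|T|\leq d}\bigl\|(u^*)_T-(u_T)^*\bigr\|^2+2(2M+1)^d4^d\,\bigl\|B_d(u)^*\bigr\|^2 .
\]
By Proposition~\ref{proposition: sampling} and the definition of a local part, the expectation of the right-hand side is at most \(2\varepsilon^2+o(1)\).

For the last term, since \(sd\geq1\), we have
\[
\|AG'-G'\|^2\leq s\,\cE(G')+\Theta,\qquad\text{where }\Theta\coloneqq\sum_{T\not\subseteq J,\ |T|\leq d}\|G'_T\|^2\leq1 .
\]
Here \(\E_Y[s\,\cE(G')]\leq s\,\E_YI(G')\leq\varepsilon^2\). We bound \(\Theta\) as in Friedgut's junta theorem~\cite{fr98}. The dual form of~\eqref{eq: hyper} is \(\|H^{\leq d}\|\leq(3m)^{d/2}\|H\|_{4/3}\). Moreover, \(|L_iG'|\leq1\) and \(\sum_i\|L_iG'\|_1\leq I(G')\). Therefore
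\[
\Theta\leq\sum_{i\notin J}\bigl\|(L_iG')^{\leq d}\bigr\|^2\leq(3m)^d\sum_{i\notin J}\|L_iG'\|_1^{3/2}\leq(3m)^dI(G')^{3/2}M^{-1/2}.
\]
By Markov's inequality, \(I(G')\leq K/\varepsilon^2\) except with probability \(\varepsilon^2\). Thus \(\E_Y\Theta\leq2\varepsilon^2\) by the choice of \(M\), and~\eqref{eq: step two} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary: mis}]
If the claim fails, then for each \(j\geq1\) there is a function which satisfies the hypothesis but not the conclusion with \(d=j\) and \(\tau=1/j\). After adding dummy coordinates, we may assume that the number of coordinates increases with \(j\). These functions form a resilient sequence, which contradicts Theorem~\ref{theorem: main}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: tail}]
All implied constants in this proof are absolute. Let \(m\coloneqq\lceil2k/\varepsilon\rceil\). Choose \(M\leq(2k/\varepsilon)^{O(k)}\) such that the bound in Lemma~\ref{lemma: invariance}, with \(r=1\) and \(d=k\), is at most \(\varepsilon/\sqrt k\). Let \(F\coloneqq f^*\) and \(Q\coloneqq F^{\leq k}\), and let \(J\) consist of the indices of the \(M\) largest of the numbers \(\|L_iQ\|\).

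We first fix \(Y\) and argue on \([m]^n\), following~\cite{kko}. Let
\[
\kappa(y)\coloneqq\dist(y,\{0,1\})^2=(y-\tfrac12)^2-|y-\tfrac12|+\tfrac14 .
\]
Since \(F\) is Boolean, \(\E\kappa(Q(Z_0))\leq W_{>k}(F)\). The quadratic part of \(\kappa\) has the same expectation under \(Q(Z_0)\) and \(Q^J_0\), and the remaining part is \(1\)-Lipschitz. Lemma~\ref{lemma: invariance} thus gives
\[
\E\kappa(Q^J_0)\leq W_{>k}(F)+\varepsilon/\sqrt k .
\]
For fixed \(z\), apply Theorem~\ref{theorem: kko} with \(\phi'=Q^J(z,\cdot)\) and \(\phi=\one(\phi'>1/2)\). Then \((\phi-\phi')^2=\kappa(\phi')\), and so
\[
\Var\phi'(\gamma_0)\leq2\Var\phi(\gamma_0)+2\,\E\kappa(\phi'(\gamma_0))\leq(2C_0\sqrt k+2)\,\E\kappa(\phi'(\gamma_0)).
\]
Averaging over \(z\) and using~\eqref{eq: hybrid}, we get
\begin{equation}\label{eq: junta}
\sum_{T\not\subseteq J,\ |T|\leq k}\|F_T\|^2=O\bigl(\sqrt k\,W_{>k}(F)+\varepsilon\bigr).
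\end{equation}

We now return to \(\Omega\). Define \(\tau>0\) by \(\tau^2=\varepsilon(M+1)^{-k}\). Treating the sets \(T\subseteq J\) and \(T\not\subseteq J\) separately, we find that for every \(Y\),
\[
\sum_{|T|\leq k}\bigl\|\bigl(f_T\one(|f_T|\leq\tau)\bigr)^*\bigr\|^2\leq(M+1)^k\tau^2+2\sum_{T\not\subseteq J,\ |T|\leq k}\|F_T\|^2+2\sum_{|T|\leq k}\bigl\|F_T-(f_T)^*\bigr\|^2 .
\]
Taking expectations and using~\eqref{eq: junta} and Proposition~\ref{proposition: sampling}, we obtain
\[
\sum_{|T|\leq k}\E\bigl[f_T^2;|f_T|\leq\tau\bigr]=O\bigl(\sqrt k\,W_{>k}(f)+\varepsilon\bigr).
\]
Lemma~\ref{lemma: truncation} now provides a function \(b\) with
\[
\|f-b\|^2=O\bigl(\sqrt k\,W_{>k}(f)+\varepsilon\bigr)\qquad\text{and}\qquad I(b)\leq k2^{k+1}/\tau\leq(2k/\varepsilon)^{O(k^2)}.
\]
For \(\theta\in[1/3,2/3]\), let \(g_\theta\coloneqq\one(b>\theta)\). Then \(P(f(X_0)\neq g_\theta(X_0))\leq9\|f-b\|^2\) for every such \(\theta\), and \(\int_{1/3}^{2/3}I(g_\theta)\,d\theta\leq I(b)\). Hence some \(g_\theta\) has both of the required properties.
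\end{proof}

\section{Proof of the result on tameness}\label{sec: tameness}

Theorem~\ref{theorem: main} bounds the probability that \(f_n(X_t)\) takes the same value at all points of a grid. To prove Theorem~\ref{theorem: tamest}, we must also show that different values at two grid points force many changes in between. For this we use the following property. For \(d\geq1\) and \(i\in[n]\), let
\[
V_{i,d}(f)\coloneqq\sum_{T\ni i,\ |T|\leq d}f_T^2 .
\]
We call a sequence of Boolean functions \emph{diffuse} if \(\sum_i\E V_{i,d}(f_n)^2\to0\) for every \(d\). A diffuse sequence is resilient, by~\eqref{eq: boost} and the bound \(\max_{1\leq|T|\leq d}f_T^4\leq\sum_iV_{i,d}(f)^2\).

\begin{lemma}\label{lemma: diffuse}
Under either assumption of Theorem~\ref{theorem: tamest}, the sequence \((f_n)\) is diffuse.
\end{lemma}

\begin{proof}
Fix \(d\), drop the index \(n\), and let \(v\coloneqq p(1-p)\). On the cube we have \(f_T=\hat f(T)\chi_T\), where \(\chi_T(x)=\prod_{i\in T}(x(i)-p)/\sqrt v\). All sets in this proof have size at most \(d\).

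In case (a), transitivity gives \(\sum_{T\ni i}\hat f(T)^2\leq d/n\), and hence \(V_{i,d}(f)\leq v^{-d}d/n\) pointwise. Thus \(\sum_i\E V_{i,d}(f)^2\leq v^{-d}d^2/n\), which tends to zero by~\eqref{eq: bias}.

In case (b), replacing \(f(x)\) by \(1-f(1-x)\) if necessary, we may assume that \(p\leq1/2\). Let
\[
a_R\coloneqq v^{-|R|}\sum_{T\supseteq R}\hat f(T)^2 .
\]
These are truncations of the generalised influences of~\cite{kllm}, and they satisfy \(\sum_Rv^{|R|}a_R\leq2^d\). Since \(\E\chi_{\{i\}}^4\leq1/v\),
\begin{equation}\label{eq: generalised}
\sum_i\E V_{i,d}(f)^2\leq\sum_{T,T'}|T\cap T'|\,\hat f(T)^2\hat f(T')^2v^{-|T\cap T'|}\leq d\sum_{R\neq\emptyset}v^{|R|}a_R^2 .
\end{equation}
For \(R\neq\emptyset\), let \(D_Rf\) be the iterated difference of \(f\) in the bits of \(R\). Let \(f^0_R\) and \(f^1_R\) be obtained from \(f\) by setting all of these bits to \(0\) and to \(1\), respectively. Then \(a_R\leq\|D_Rf\|^2\), and since \(f\) is increasing and Boolean, \((D_Rf)^2\leq4^d(f^1_R-f^0_R)\). Furthermore,
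\[
\E f_R^1-\E f\geq(1-p)^{|R|}\bigl(\E f^1_R-\E f^0_R\bigr).
\]
It follows that
\begin{equation}\label{eq: booster}
a_R\leq4^d\qquad\text{and}\qquad a_R\leq8^d\bigl(\E f^1_R-\E f\bigr).
\end{equation}
The first of these bounds also holds for \(R=\emptyset\).

Fix \(\tau>0\), let \(\mathcal B\coloneqq\{R\neq\emptyset\colon a_R>\tau\}\), and let \(N\coloneqq\sum_{R\in\mathcal B}a_R\one(X_0(R)\equiv1)\). For every set \(S\), since \(p\leq2v\),
\[
\sum_{R'\supseteq S}p^{|R'\setminus S|}a_{R'}\leq2^dv^{-|S|}\sum_{T\supseteq S}2^{|T\setminus S|}\hat f(T)^2\leq4^da_S\leq16^d .
\]
Expanding \(N^2\) as a sum over pairs \((R,R')\), and grouping the sets \(R'\) according to \(S=R\cap R'\), we obtain \(\E N^2\leq32^d\,\E N\). By the Cauchy--Schwarz inequality, \(\E N\leq32^dP(N>0)\). If \(N>0\), then \(B_d(f-\E f)(X_0)\geq8^{-d}\tau\) by~\eqref{eq: booster}. Resilience therefore gives \(\E N\to0\). Finally, the right-hand side of~\eqref{eq: generalised} is at most \(d(2^d\tau+4^d\,\E N)\), and \(\tau\) is arbitrary.
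\end{proof}

We next show that, after smoothing, a diffuse sequence has asymptotically continuous paths. Long~\cite{long} uses the related fact that low degree projections of transitive functions have small jumps.

\begin{lemma}\label{lemma: continuity}
Let \((f_n)\) be diffuse, let \(\delta>0\) and \(\eta\in(0,1]\), and put \(h_n\coloneqq P_\delta f_n\). Then, with an absolute constant \(C\),
\[
\limsup_{n\to\infty}P\Bigl(\sup_{s,t\in[0,1],\ |s-t|\leq\eta}|h_n(X_s)-h_n(X_t)|\geq1/3\Bigr)\leq C\eta/\delta^2 .
\]
\end{lemma}

\begin{proof}
We drop the index \(n\), and first show that \(\theta\coloneqq\sum_i\E(\Delta_ih)^4\) tends to zero. Write \(h=h'+h''\), where \(h'=h^{\leq d}\). Since \(|\Delta_ih|\leq1\), we have \((\Delta_ih)^4\leq16(\Delta_ih')^4+4(\Delta_ih'')^2\). Also, \(\|\Delta_ih'\|_4\leq2\|L_ih'\|_4\). Applying~\eqref{eq: square function} to \(L_ih'\), we get
\[
\theta\leq256\,C_d\sum_i\E V_{i,d}(f)^2+8\max_{k>d}ke^{-2\delta k}.
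\]
Letting \(n\to\infty\) and then \(d\to\infty\) shows that \(\theta\to0\).

We next recall the standard reverse Poincar\'e inequality. Let
\[
\Gamma_i(g)(x)\coloneqq\tfrac12\E\bigl(g(R_ix)-g(x)\bigr)^2\qquad\text{and}\qquad\Gamma\coloneqq\sum_i\Gamma_i .
\]
If \(P_s^{-i}\) is the semigroup of the coordinates other than \(i\), then Jensen's inequality gives \(\Gamma_i(P_sg)\leq e^{-2s}P_s^{-i}\Gamma_i(g)\leq P_s\Gamma_i(g)\). Hence
\[
\tfrac14\geq P_\delta(f^2)-(P_\delta f)^2=2\int_0^\delta P_s\Gamma(P_{\delta-s}f)\,ds\geq2\delta\,\Gamma(h)
\]
pointwise.

The martingale \(\mathcal M_t\coloneqq h(X_t)-h(X_0)+\int_0^tLh(X_s)\,ds\) therefore has predictable quadratic variation \(\int_0^t2\Gamma(h)(X_s)\,ds\leq t/(4\delta)\). The expected sum of the fourth powers of its jumps up to time \(t\) is \(t\theta\). By the Burkholder--Davis--Gundy inequality,
\[
\E\sup_{s\leq t}\mathcal M_s^4=O(t^2/\delta^2+t\theta).
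\]
Moreover, \(\E(\int_0^t|Lh(X_s)|\,ds)^2\leq t^2\|Lh\|^2\leq t^2/\delta^2\). Consequently,
\[
P\Bigl(\sup_{s\leq2\eta}|h(X_s)-h(X_0)|\geq1/6\Bigr)=O(\eta^2/\delta^2+\eta\theta).
\]
The lemma follows by stationarity and a union bound over the starting times \(j\eta\in[0,1]\).
\end{proof}

The last lemma compares the behaviour just after a change with the behaviour just before it. Time reversal is used in a similar way in the potential theory of symmetric Markov processes.

\begin{lemma}\label{lemma: no isolated change}
Let \((f_n)\) be diffuse, let \(\ell\in(0,1]\) and let \(K\geq1\) be an integer. Let \(\mathcal A_n\) be the event that \(f_n(X_t)\) changes at most \(K\) times in \((0,\ell]\). Then
\[
\lim_{n\to\infty}P\bigl(\mathcal A_n\cap\{f_n(X_0)\neq f_n(X_\ell)\}\bigr)=0 .
\]
\end{lemma}

\begin{proof}
We again drop the index \(n\). Let \(\zeta_0\coloneqq0\), and let \(\zeta_1,\zeta_2,\dots\) be the successive times at which \(f(X_t)\) changes. Put \(G_j\coloneqq\zeta_{j+1}-\zeta_j\), with \(G_j\coloneqq\infty\) if \(\zeta_j=\infty\). It suffices to prove the claim along subsequences on which \((G_0,\dots,G_K)\) converges in distribution in \([0,\infty]^{K+1}\).

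Fix \(\varepsilon>0\). Choose \(\delta>0\) such that the limiting laws of \(G_0,\dots,G_K\) give total mass less than \(\varepsilon\) to \((0,2\delta]\). Then, for every \(\eta\in(0,\delta)\),
\begin{equation}\label{eq: gaps}
\limsup_{n\to\infty}\sum_{j=0}^KP(\eta\leq G_j\leq2\delta)\leq\varepsilon .
\end{equation}
Let \(h\coloneqq P_\delta f\), and take \(\eta<\min(\delta,\ell,1/(K+2))\). On \(\mathcal A\), the changes divide \([0,\ell]\) into at most \(K+1\) intervals. Call such an interval \emph{long} if its length exceeds \(\eta\). We now discard three events.

First, note that \(|h-f|(x)=P(f(X_\delta)\neq f(x)\mid X_0=x)\). By the strong Markov property at time \(\zeta_j+\eta\),
\[
P\bigl(\zeta_j<\infty,\ G_j>\eta,\ |h-f|(X_{\zeta_j+\eta})>1/3\bigr)\leq3P(\eta<G_j\leq\eta+\delta).
\]
By~\eqref{eq: gaps}, outside a subset of \(\mathcal A\) of probability at most \(3\varepsilon+o(1)\), every long interval \((a,b)\) satisfies
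\begin{equation}\label{eq: forward}
|h-f|(X_{a+\eta})\leq1/3 .
\end{equation}
Second, the law of the path on \([0,\ell]\) is invariant under time reversal, and so is \(\mathcal A\) up to a null set. Hence, outside another subset of probability at most \(3\varepsilon+o(1)\), every long interval \((a,b)\) satisfies
\begin{equation}\label{eq: backward}
|h-f|(X_{(b-\eta)-})\leq1/3 .
\end{equation}
Third, for \(0\leq j<\lfloor\ell/\eta\rfloor\), consider the event that there is a change in \((j\eta,(j+1)\eta]\) and there are at most \(K\) changes in \((j\eta,j\eta+\ell]\). These events all have the same probability. At most \(K\) of them can occur, as one sees by considering the first that does. Hence each has probability at most \(K/\lfloor\ell/\eta\rfloor\). By this and time reversal, the first and the last interval are both long, outside a subset of \(\mathcal A\) of probability at most \(2K/\lfloor\ell/\eta\rfloor\).

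Suppose now that \(\mathcal A\) occurs, that none of the discarded events does, and that \(f(X_0)\neq f(X_\ell)\). Then there are two long intervals \((a,b)\) and \((a',b')\), with \(b\leq a'\) and no long interval between them, on which \(f(X_t)\) takes different values. We have \(a'-b\leq(K-1)\eta\), and by~\eqref{eq: forward} and~\eqref{eq: backward},
\[
\bigl|h(X_{a'+\eta})-h(X_{(b-\eta)-})\bigr|\geq1/3 .
\]
Thus \(h(X_t)\) changes by at least \(1/3\) within time \((K+2)\eta\). Using Lemma~\ref{lemma: continuity}, we conclude that
\[
\limsup_{n\to\infty}P\bigl(\mathcal A\cap\{f(X_0)\neq f(X_\ell)\}\bigr)\leq6\varepsilon+\frac{2K}{\lfloor\ell/\eta\rfloor}+\frac{C(K+2)\eta}{\delta^2}.
\]
It remains to let \(\eta\to0\) and then \(\varepsilon\to0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: tamest}]
By Lemma~\ref{lemma: diffuse}, the sequence \((f_n)\) is diffuse, and hence resilient. Fix \(N\geq1\), and let \(\mathcal G\coloneqq\{j2^{-N}\colon0\leq j\leq2^N\}\). Applying Lemma~\ref{lemma: no isolated change} to each of the \(2^N\) intervals between consecutive points of \(\mathcal G\), we get
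\[
P(C_{f_n}\leq K)\leq P\bigl(f_n(X_t)=1\text{ for all }t\in\mathcal G\bigr)+P\bigl(f_n(X_t)=0\text{ for all }t\in\mathcal G\bigr)+o(1).
\]
Now apply Theorem~\ref{theorem: main}(ii), with constant local parts, to \((f_n)\) and to \((1-f_n)\). Since \(-U\) has the same law as \(U\),
\[
\limsup_{n\to\infty}P(C_{f_n}\leq K)\leq P\bigl(\Phi(U_t)\leq\mu\text{ for all }t\in\mathcal G\bigr)+P\bigl(\Phi(U_t)\geq\mu\text{ for all }t\in\mathcal G\bigr).
\]
As \(U\) has continuous paths, the right-hand side tends to \(q(\mu)\) when \(N\to\infty\).
\end{proof}

\begin{remark}
The proof gives the conclusion of Theorem~\ref{theorem: tamest} for every diffuse sequence on arbitrary product spaces. For \(K=0\) the lemmas of this section are not needed, and resilience suffices. We do not know whether resilience alone suffices for \(K\geq1\).
\end{remark}

\begin{remark}\label{remark: sat}
Fix \(k\geq2\), let the bits be indexed by the \(n=2^k\binom Nk\) clauses of size \(k\) in \(N\) variables, and let \(np_n\asymp N\). Let \(f_n\) be the indicator that the formula consisting of the clauses present is unsatisfiable. This function is increasing. We check that \((f_n)\) is resilient, by an argument in the spirit of~\cite{fr99}.

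Fix \(d\). Conditioning at most \(d\) clauses to be absent changes probabilities by \(O(dp_n)=o(1)\). For \(j\leq d\), the expected number of sets of \(j\) present clauses which involve fewer than \(j\) variables is \(O(N^{j-1}p_n^j)=o(1)\). By Hall's theorem, with high probability every set of at most \(d\) present clauses is thus implied by \(d\) literals on distinct variables. By monotonicity and symmetry, it is enough to show that imposing \(d\) independent uniform literals raises the probability of unsatisfiability by \(o(1)\).

Impose them one at a time. Suppose that the current formula is satisfiable, and that exactly \(\beta N\) of its variables take the same value in all solutions. The next literal then destroys satisfiability with probability \(\beta/2\), while a uniform clause would do so with probability \((\beta/2)^k+o(1)\). Adding a uniform clause changes the law of \(X_0\) by \(o(1)\) in total variation. Hence \(\E[\beta^k;\text{satisfiable}]\to0\), and so \(\E[\beta;\text{satisfiable}]\to0\), as required.

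Consequently, at any density where the probability of satisfiability tends to \(1/2\), dynamical random \(k\)-SAT is asymptotically no more noise stable than Majority. Moreover, for each fixed \(K\), it switches more than \(K\) times in unit time with probability at least \(\frac2\pi\arccos(1/e)-o(1)\).
\end{remark}

\end{document}
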